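\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[margin=2cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Definition}{Definition}[section]
\newtheorem{Remark}{Remark}[section]
\newenvironment{proof}{\par\noindent\textbf{\emph{Proof.}} }{\hfill$\blacksquare$\par\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\eps}{\varepsilon}

\title{\bf Optimal decay rate of large periodic entropy solutions of 1D isentropic gas dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the one dimensional isentropic Euler equations with periodic data and any adiabatic exponent $\gamma>1$. We prove that every bounded entropy solution converges to its mean value in $L^2$ at the rate $1/t$. The solution may be arbitrarily large, may have unbounded variation and may contain vacuum. The rate is optimal. It is the one obtained by Glimm and Lax for solutions of small oscillation, whereas for large solutions the convergence was known without a rate. The proof is a multiplier method based on nonlinear functions of the Riemann invariants, in which the shocks take the place of a damping term.
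\end{abstract}

\section{Introduction}

We study the large time behavior of a polytropic gas on the circle $\T=\R/\mathbb Z$. The motion is governed by
\begin{equation}\label{prob}
\left\{\begin{array}{l}
\rho_t+(\rho u)_x=0,\\[2pt]
(\rho u)_t+\big(\rho u^2+\frac1\gamma\rho^\gamma\big)_x=0,
\end{array}\right.
\qquad (t,x)\in(0,T)\times\T,
\end{equation}
where $\rho\ge0$ is the density, $u$ is the velocity, $\gamma>1$ and $0<T\le\infty$. We write $U=(\rho,\rho u)$ and we denote by $\bar U$ its mean value, which is conserved. Smooth solutions also conserve energy, so that a solution can approach $\bar U$ only through the dissipation caused by shocks. The question is how fast this happens.

For a scalar conservation law with uniformly convex flux, Lax \cite{Lax} showed that periodic solutions decay like $1/t$. Glimm and Lax \cite{GL} obtained the same rate, in total variation, for the solutions that they constructed for genuinely nonlinear $2\times2$ systems. Their theory requires data of small oscillation. So do its extension by Bianchini, Colombo and Monti \cite{BCM} and the description of the asymptotic profile by Dafermos \cite{Daf}. For \eqref{prob}, it covers small perturbations of a constant state with positive density.

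For general large data, the available solutions of \eqref{prob} are the bounded entropy solutions given by compensated compactness \cite{DiP83,DCL,LPT,LPS}. They may contain vacuum, and no bound on their variation is known. Chen and Frid \cite{CF} proved that they converge to $\bar U$. The argument combines scale invariance with compactness and gives no rate. Rates are known when a friction term is added, see for instance \cite{PZ}. There are also regularity and rigidity results for bounded solutions away from vacuum, due to Golse \cite{Gol} and to Ancona, Marconi and Talamini \cite{AMT}. To our knowledge, it has remained open whether the Glimm--Lax rate, or any algebraic rate, holds for large periodic solutions of \eqref{prob} with general $\gamma$.

We answer this question. For every $\gamma>1$, every bounded entropy solution satisfies
\[
\|U(t)-\bar U\|_{L^2(\T)}\le \frac Ct ,
\]
where $C$ depends only on $\gamma$, on the mean density and on the $L^\infty$ bound of the solution. No function $o(1/t)$ can replace the right-hand side.

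Our starting point is the work of Kafnemer, Mebkhout, Jean and Chitour \cite{KMJC} on the linearly damped string in $L^p$. Following Haraux \cite{Har}, they use integrals of convex functions of the Riemann invariants as energies. They then run the multiplier method \cite{Kom} with nonlinear functions of these invariants and one nonlocal multiplier, and they reach an inequality $\int_S^TE\le CE(S)$. For \eqref{prob}, the convex functions of the Riemann invariants are replaced by the weak entropies of \cite{LPT}, whose productions are all controlled by the loss of energy. We take primitives in $x$ of these entropies as multipliers and we reach
\[
\int_S^TE(t)^2\,dt\le C\,E(S)^{3/2}
\]
for the relative energy $E$.

Several ingredients come from elsewhere. The identity produced by our multipliers is the interaction identity of Bony and Varadhan \cite{Bony,Tar}, which Golse and Perthame \cite{Gol,GP} used as a quantitative div--curl lemma. The idea that a few entropies yield a positive quartic form near a constant state is due to DiPerna \cite{DiP85}. The sign in Section~\ref{se:second} comes from the kinetic structure found in \cite{LPT}. Two points are new. The first is an explicit combination of multipliers which is positive on the whole state space, vacuum included. The second is a lower bound on time intervals of length one, in which the interactions between the two wave families cancel.

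Section~\ref{se:not} fixes the notations, and Section~\ref{se:ex} recalls the existence and compactness theory. The main result is stated and proved in Section~\ref{se:main}. Its optimality is shown in Section~\ref{se:opt}. Three auxiliary lemmas are placed in an appendix.

\section{Statement and main notations of the problem}\label{se:not}

Set $\theta=\frac{\gamma-1}2$ and $\lambda=\frac{3-\gamma}{2(\gamma-1)}>-\frac12$. Let $\omega$ be the probability measure on $(-1,1)$ proportional to $(1-s^2)^\lambda ds$. It is even, and
\begin{equation}\label{mom}
\int s^2\,d\omega=\frac\theta\gamma,\qquad \int s^4\,d\omega=\frac{3\theta^2}{\gamma(2\gamma-1)}.
\end{equation}
The Riemann invariants of \eqref{prob} are $u\pm\rho^\theta/\theta$. As $s$ runs over $(-1,1)$, the quantity $v_s=u+s\rho^\theta/\theta$ runs over the interval between them. For $\psi\in C^2(\R)$, the associated weak entropy and its flux \cite{LPT} are
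\begin{equation}\label{ent}
\eta_\psi(\rho,u)=\rho\int\psi(v_s)\,d\omega(s),\qquad
q_\psi(\rho,u)=\rho\int(u+s\rho^\theta)\,\psi(v_s)\,d\omega(s).
\end{equation}
For $\rho>0$ they satisfy the compatibility relations
\begin{equation}\label{compat}
\partial_\rho q=u\,\partial_\rho\eta+\rho^{\gamma-2}\partial_u\eta,\qquad
\partial_uq=\rho\,\partial_\rho\eta+u\,\partial_u\eta .
\end{equation}

\begin{Definition}\label{def}
An entropy solution in an open set is a pair $(\rho,u)$ of bounded measurable functions, with $\rho\ge0$, such that $\partial_t\eta_\psi(\rho,u)+\partial_xq_\psi(\rho,u)\le0$ in the sense of distributions for every convex $\psi\in C^2(\R)$.
\end{Definition}

The choices $\psi=\pm1$ and $\psi=\pm v$ give \eqref{prob}. We work under the following hypothesis.

\medskip\noindent
$\mathbf{(H)}$ The pair $(\rho,u)$ is an entropy solution in $(0,T)\times\T$ with values in $\K=[0,M]\times[-M,M]$, and its mean density $\bar\rho$ is positive.

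\begin{Remark}\label{rem:norm}
Let $\bar U=(\bar\rho,\bar\rho\bar u)$. The functions $\rho/\bar\rho$ and $(u-\bar u)/\bar\rho^\theta$, evaluated at $(\bar\rho^{-\theta}t,\,x+\bar u\bar\rho^{-\theta}t)$, form again an entropy solution, because this transformation only composes $\psi$ with an affine map. After changing $M$, we may therefore assume in all proofs that $\bar U=(1,0)$ and $M>1$. The letters $c$ and $C$ then denote positive constants depending only on $\gamma$ and $M$.
\end{Remark}

We set
\[
h=\rho-1,\qquad V=(h,u),\qquad \av f(t)=\int_\T f(t,x)\,dx .
\]
Functions of $(\rho,u)$ are also viewed as functions of $V$. The notation $O(|V|^k)$ refers to a bound valid on all of $\K$. For a function which is bounded on $\K$, such a bound only has to be checked near $V=0$.

We introduce the functions of $\rho$
\[
H=\frac{\rho^{\gamma-1}-1}{\gamma-1},\quad P=\frac{\rho^\gamma-1}\gamma,\quad
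\Pi=\int_1^\rho H(r)\,dr,\quad J=\int_1^\rho r^{\gamma-1}H(r)\,dr,\quad I=\int_1^\rho H(r)^2\,dr .
\]
Both $\Pi$ and $J$ are positive for $\rho\ne1$. Differentiation shows that
\begin{equation}\label{ids}
\rho H=P+\Pi,\qquad P=h+(\gamma-1)\Pi,\qquad J=\Pi+(\gamma-1)I,\qquad \rho^\gamma H=P+(2\gamma-1)J .
\end{equation}

We call \emph{admissible pair} any pair $A=(\eta_\psi+c_1,\,q_\psi+c_2)$ with $\psi\in C^2(\R)$ and $c_1,c_2\in\R$. For $A=(\eta,q)$ and $\tilde A=(\tilde\eta,\tilde q)$ we write
\[
\dv A=\partial_t\eta+\partial_xq,\qquad A\wedge\tilde A=\eta\tilde q-\tilde\eta q ,
\]
the divergence being taken along the solution. By \eqref{mom} and \eqref{ent}, the polynomials
\[
1,\qquad v,\qquad \frac{v^2}2-\frac1{\gamma-1},\qquad \frac{\gamma v^3}6-\frac v{\gamma-1}
\]
generate, up to additive constants, the following admissible pairs $A_i=(\eta_i,q_i)$:
\begin{equation}\label{pairs}
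\begin{aligned}
\eta_0&=h, & q_0&=u\eta_0+u,\\
\eta_1&=\rho u, & q_1&=u\eta_1+P,\\
\eta_2&=\tfrac12\rho u^2+\Pi, & q_2&=u\eta_2+uP,\\
\eta_3&=\tfrac\gamma6\rho u^3+\rho uH,\qquad & q_3&=u\eta_3+\tfrac12\rho^\gamma u^2+J .
\end{aligned}
\end{equation}
Their expansions at $V=0$ are
\begin{equation}\label{taylor}
\begin{aligned}
A_0&=(h,u)+O(|V|^2), & A_1&=(u,h)+O(|V|^2),\\
A_2&=\big(\tfrac{h^2+u^2}2,\,hu\big)+O(|V|^3),\qquad & A_3&=\big(hu,\,\tfrac{h^2+u^2}2\big)+O(|V|^3).
\end{aligned}
\end{equation}

The relative energy is $E(t)=\av{\eta_2}(t)$. The function $\eta_2$ is continuous on $\K$ and positive for $V\neq0$. It has a nondegenerate minimum at $V=0$. Distinguishing the cases $\rho\le\frac12$ and $\rho>\frac12$, we get
\begin{equation}\label{equiv}
c|V|^2\le\eta_2\le C|V|^2,\qquad c|V|\le|U-\bar U|\le C|V|\qquad\text{on }\K .
\end{equation}

The next standard fact replaces the dissipation identity of a damped equation.

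\begin{Proposition}\label{prop:diss}
The distribution $\mu=-\dv A_2$ is a nonnegative measure. The energy $E$ has a nonincreasing right-continuous representative on $[0,T)$, which we use from now on, and
\[
\mu\big((S,S')\times\T\big)=E(S)-E(S'-)\le E(S).
\]
For every admissible pair $A$ there is a constant $C_A$, depending only on $A$, $\gamma$ and $M$, such that $|\dv A|\le C_A\,\mu$.
\end{Proposition}
\begin{proof}
The function generating $A_2$ is convex, hence $\mu\ge0$. Integrating in $x$ gives the statements on $E$. Let $A$ be generated by $\psi$. Only the values of $\psi$ on a compact interval determined by $\gamma$ and $M$ matter, so we may assume that $C_A=\sup_\R|\psi''|$ is finite. It remains to apply Definition~\ref{def} to the convex functions $C_Av^2/2\pm\psi$.
\end{proof}

\section{Existence and compactness}\label{se:ex}

The following theorem is due to DiPerna \cite{DiP83} and to Ding, Chen and Luo \cite{DCL} for certain ranges of $\gamma$. It was proved by Lions, Perthame and Tadmor \cite{LPT} for $\gamma\ge3$, and by Lions, Perthame and Souganidis \cite{LPS} for $1<\gamma<3$. For the periodic setting, see also \cite{CF}.

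\begin{Theorem}[Existence and compactness]\label{thm:comp}
Let $\gamma>1$.
\begin{enumerate}
\item[(i)] For all $\rho_0,u_0\in L^\infty(\T)$ with $\rho_0\ge0$, there is an entropy solution in $(0,\infty)\times\T$ with initial data $(\rho_0,\rho_0u_0)$. It takes values in $\K$, for some $M$ depending only on $\gamma$, $\|\rho_0\|_\infty$ and $\|u_0\|_\infty$.
\item[(ii)] If $(\rho_n,u_n)$ are entropy solutions in $(0,1)\times\R$ with values in a fixed set $\K$, then a subsequence of $(\rho_n,\rho_nu_n)$ converges almost everywhere.
\end{enumerate}
\end{Theorem}

Item (i) shows that $\mathbf{(H)}$ places no restriction on bounded data of positive mass. Item (ii) is local in $(t,x)$, and it is used only in Proposition~\ref{prop:strong}. Uniqueness plays no role, since our estimates hold for all entropy solutions.

\section{Decay at the rate $1/t$}\label{se:main}

We begin with the qualitative result of Chen and Frid \cite{CF}. We repeat their argument, because we need the convergence to be uniform with respect to the solution.

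\begin{Proposition}[Strong stability]\label{prop:strong}
For every $\eps>0$ there is $T_0=T_0(\gamma,M,\eps)$ such that $E(T_0)\le\eps^2$ for every solution satisfying $\mathbf{(H)}$ with $\bar U=(1,0)$ and $T>T_0$.
\end{Proposition}
\begin{proof}
Otherwise there are solutions $U_n$, defined beyond time $n$, with $E_n(n)>\eps^2$. The functions $U_n(nt,nx)$ are entropy solutions in $(0,1)\times\R$. They have period $1/n$ in $x$ and mean $\bar U$, so they converge weakly-$*$ to $\bar U$. By Theorem~\ref{thm:comp}(ii), a subsequence converges almost everywhere. Along it, $\int_0^1E_n(nt)\,dt\to0$ by \eqref{equiv}. This is impossible, since $E_n(nt)>\eps^2$ for $t<1$.
\end{proof}

We can now state the main result.

\begin{Theorem}[Decay rate]\label{thm:main}
Let $\gamma>1$ and assume $\mathbf{(H)}$. There is a constant $C$, depending only on $\gamma$, $M$ and $\bar\rho$, such that for almost every $t\in(0,T)$,
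\begin{equation}\label{main}
\|U(t)-\bar U\|_{L^2(\T)}\le\frac Ct,\qquad
\int_t^T\|U(s)-\bar U\|_{L^4(\T)}^4\,ds\le\frac C{t^3}.
\end{equation}
\end{Theorem}

\begin{Remark}
For solutions of period $L$, scaling gives the bound $CL/t$ for the quadratic mean of $U(t)-\bar U$, with the same $C$. Solutions with $\rho$ even and $u$ odd describe a gas enclosed between two walls, so this situation is covered as well.
\end{Remark}

The theorem will follow from an integral inequality for the energy.

\begin{Proposition}\label{prop:int}
Assume $\mathbf{(H)}$ with $\bar U=(1,0)$. Then
\begin{equation}\label{int}
\int_S^TE(t)^2\,dt\le C\,E(S)^{3/2}\qquad\text{for all } S\in[0,T).
\end{equation}
\end{Proposition}

The proof occupies Sections~\ref{se:mult}--\ref{se:end}. We first derive the identity attached to a general multiplier. We then choose the multipliers so that the local terms of this identity control $|V|^4$. Finally we deal with the terms involving mean values.

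\subsection{The multiplier identity}\label{se:mult}

Let $G$ be the $1$-periodic function equal to $\frac12-x$ on $(0,1)$. Then $|G|\le\frac12$ and $(G*f)_x=f-\av f$, where $*$ is the convolution on $\T$. Given two admissible pairs, we multiply the balance law of the second one by $G*\eta$, where $\eta$ is the entropy of the first one.

\begin{Lemma}\label{lem:mult}
Let $A=O(|V|)$ and $\tilde A=O(|V|^2)$ be admissible pairs. For all finite $0\le S<S'\le T$,
\[
\left|\int_S^{S'}\Big(\av{A\wedge\tilde A}-\av A\wedge\av{\tilde A}\Big)dt\right|\le C\,E(S)^{3/2},
\]
where $C$ also depends on the two pairs.
\end{Lemma}
\begin{proof}
Let $(\eta,q)$ and $(\tilde\eta,\tilde q)$ be the mollifications in $(t,x)$, at scale $\delta$, of $A$ and $\tilde A$ evaluated along the solution. Let $f$ and $\tilde f$ be their divergences. On $[S+\delta,S'-\delta]$, Proposition~\ref{prop:diss} and \eqref{equiv} give
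\begin{equation}\label{l1}
\av{|\eta|}\le CE(S)^{1/2},\qquad \av{|\tilde\eta|}\le CE(S),\qquad
\int_{S+\delta}^{S'-\delta}\av{|f|+|\tilde f|}\,dt\le CE(S).
\end{equation}
The multiplier $\Lambda=G*\eta$ satisfies $\Lambda_x=\eta-\av\eta$ and $\Lambda_t=-(q-\av q)+G*f$. An integration by parts yields
\[
\frac d{dt}\av{\Lambda\tilde\eta}=\av{(\eta-\av\eta)\tilde q}-\av{(q-\av q)\tilde\eta}+\av{\Lambda\tilde f}+\av{(G*f)\tilde\eta}.
\]
We integrate over $[S+\delta,S'-\delta]$. By \eqref{l1}, the boundary terms and the integral of $\av{\Lambda\tilde f}$ are at most $CE(S)^{3/2}$ in absolute value. The integral of the last term is at most $CE(S)^2\le CE(S)^{3/2}$, since $E\le C$. Letting $\delta\to0$ gives the result by dominated convergence.
\end{proof}

\subsection{First pair of multipliers}\label{se:first}

We use the multipliers $G*\eta_1$ and $G*(\eta_0+\gamma\eta_2)$ on the balance laws of $A_2$ and $A_3$ respectively. The resulting local term is
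\[
\Psi_0=A_1\wedge A_2+(A_0+\gamma A_2)\wedge A_3 .
\]
Let $\Delta=\{(\rho,u):|u|+\rho^\theta/\theta\le1/\theta\}$. This is the set of states whose Riemann invariants lie between those of $\bar U$.

\begin{Lemma}\label{lem:first}
We have
\begin{equation}\label{psi0}
\Psi_0=\frac\gamma{12}\rho^{\gamma+1}u^4+\Pi J+(\gamma-1)\Big(PI-\frac12\rho u^2J\Big).
\end{equation}
This function is positive on $\Delta\setminus\{(1,0)\}$ and on $\{\rho=0\}$. Moreover $\Psi_0=Q+O(|V|^5)$, where
\begin{equation}\label{Q}
Q=\frac1{12}\Big(\gamma u^4-3(\gamma-1)u^2h^2+(4\gamma-1)h^4\Big)\ge c|V|^4 .
\end{equation}
\end{Lemma}
\begin{proof}
In a wedge product, each flux $q$ may be replaced by $q-u\eta$. From \eqref{pairs} we get
\[
A_1\wedge A_2=P\big(\tfrac12\rho u^2-\Pi\big).
\]
By \eqref{ids}, the pair $A_0+\gamma A_2$ has $\eta=\frac\gamma2\rho u^2+\rho H$ and $q-u\eta=\rho^\gamma u$. Hence
\[
(A_0+\gamma A_2)\wedge A_3=\frac\gamma{12}\rho^{\gamma+1}u^4+\frac12\rho u^2(\gamma J-\rho^\gamma H)+\rho HJ .
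\]
Again by \eqref{ids},
\[
P+\gamma J-\rho^\gamma H=-(\gamma-1)J,\qquad \rho HJ-P\Pi=\Pi J+(\gamma-1)PI ,
\]
and \eqref{psi0} follows.

On $\Delta\cup\{\rho=0\}$ we have $\rho\le1$, and Lemma~\ref{lem:ineq} gives $\frac12\rho u^2\le\Pi$ and $\Pi J\le PI$. Thus $\Psi_0\ge\Pi J$ there. This is positive unless $\rho=1$, and the only point of $\Delta$ with $\rho=1$ is $(1,0)$.

At $\rho=1$, the functions $\Pi$ and $J$ are equivalent to $h^2/2$, and $PI$ is equivalent to $h^4/3$. This gives the expression of $Q$. As a quadratic form in $(u^2,h^2)$, it is positive definite, because $9(\gamma-1)^2<4\gamma(4\gamma-1)$.
\end{proof}

\subsection{Second multiplier}\label{se:second}

The function $\Psi_0$ may be negative outside $\Delta$. We correct this with entropies that vanish on $\Delta$. Let
\[
\phi(v)=(v^2-\theta^{-2})_+^3,\qquad B_1=(\eta_\phi,q_\phi),\qquad B_2=(\eta_{v\phi},q_{v\phi}).
\]
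On $\K$ we have $|v_s|\le1/\theta+C|V|$, so $B_1$ and $B_2$ are $O(|V|^3)$.

\begin{Lemma}\label{lem:second}
There is $N=N(\gamma,M)>0$ such that $\Psi=\Psi_0+N\,B_1\wedge B_2$ satisfies
\begin{equation}\label{coer}
\Psi\ge c|V|^4\quad\text{on }\K,\qquad \Psi=Q+O(|V|^5).
\end{equation}
\end{Lemma}
\begin{proof}
Since $u+s\rho^\theta=(1-\theta)u+\theta v_s$, we have $q_\psi=(1-\theta)u\,\eta_\psi+\theta\,\eta_{v\psi}$. Therefore
\[
B_1\wedge B_2=\theta\big(\eta_\phi\,\eta_{v^2\phi}-\eta_{v\phi}^2\big)\ge0
\]
by the Cauchy--Schwarz inequality. If $\rho>0$ and $(\rho,u)\notin\Delta$, the measure $\phi(v_s)\,d\omega(s)$ is nonzero and has no atoms, so the inequality is strict.

By Lemma~\ref{lem:first}, there is $\delta>0$ such that $\Psi_0\ge c|V|^4$ for $|V|\le\delta$. The compact set $\K\cap\{|V|\ge\delta\}\cap\{\Psi_0\le0\}$ does not meet $\Delta\cup\{\rho=0\}$. Hence $B_1\wedge B_2$ has a positive lower bound on it. For $N$ large, the continuous function $\Psi$ is then positive on $\K\cap\{|V|\ge\delta\}$, which proves the first assertion. The second one holds because $B_1\wedge B_2=O(|V|^6)$.
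\end{proof}

We now collect the terms involving mean values. By the normalization, $\av{A_0}=0$ and $\av{\eta_1}=0$. By \eqref{ids}, $\av{q_1}=\av{\rho u^2+(\gamma-1)\Pi}$. Applying Lemma~\ref{lem:mult} to the three wedge products in $\Psi$, we obtain
\begin{equation}\label{master}
\left|\int_S^{S'}\big(\av\Psi-\mathcal R\big)\,dt\right|\le CE(S)^{3/2},
\end{equation}
where
\begin{equation}\label{R}
\mathcal R=-\av{\eta_2}\av{\rho u^2+(\gamma-1)\Pi}+\gamma\av{A_2}\wedge\av{A_3}+N\av{B_1}\wedge\av{B_2}.
\end{equation}
Each mean value in \eqref{R} is at most $CE$ in absolute value, so $|\mathcal R|\le CE^2$. In particular, \eqref{coer} and \eqref{master} give
\begin{equation}\label{L4}
\int_S^{S'}\av{|V|^4}\,dt\le C\int_S^{S'}E^2\,dt+CE(S)^{3/2}.
\end{equation}

\subsection{Estimate on a time interval of length one}\label{se:unit}

The term $\mathcal R$ has the same order as $\av\Psi$ and has no sign, so \eqref{master} does not yet bound $\int E^2$. We show that the unfavorable part of $\mathcal R$ cancels when the two wave families cross each other. Set
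\[
w=\frac{h+u}2,\qquad z=\frac{h-u}2 .
\]
These are the Riemann invariants of the system linearized at $\bar U$. In these variables, \eqref{Q} becomes
\begin{equation}\label{Qwz}
Q=\frac{\gamma+1}6(w^4+z^4)+\frac{3\gamma-1}3(w^3z+wz^3)+(3\gamma-1)w^2z^2 .
\end{equation}

\begin{Lemma}\label{lem:D}
For $k=1,2,3$ there are admissible pairs $D_k^\pm$ such that
\[
D_k^+=w^k\,(1,1)+O(|V|^{k+1}),\qquad D_k^-=z^k\,(1,-1)+O(|V|^{k+1}).
\]
\end{Lemma}
\begin{proof}
By \eqref{taylor}, we can take $D_1^\pm=\frac12(A_0\pm A_1)$ and $D_2^\pm=\frac12(A_2\pm A_3)$. For $k=3$, let
\[
\psi_4=\frac{\gamma v^4}{24}-\frac{v^2}{2(\gamma-1)}+\frac1{2(\gamma-1)^2},\qquad \kappa=\frac{I(0)}2<0 .
\]
From \eqref{mom} and \eqref{ent},
\[
\eta_4:=\eta_{\psi_4}+\kappa=\frac\gamma{24}\rho u^4+\frac12\rho u^2H+\frac12I=\frac{h^3}6+\frac{hu^2}2+O(|V|^4).
\]
Let $\psi_*$ be the odd primitive of the even polynomial $\psi_4+\kappa$. Then $\eta_{\psi_*}(\rho,0)=0$ and $\partial_u\eta_{\psi_*}=\eta_{\psi_4}+\kappa\rho=\eta_4+\kappa h$. Hence $\eta_{\psi_*}=\kappa hu+O(|V|^4)$. Since $\eta_3=\frac\gamma6\rho u^3+u(h+\gamma\Pi)$ by \eqref{ids}, we get
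\[
\eta_5:=\frac1\gamma\Big(\eta_3-\frac{\eta_{\psi_*}}\kappa\Big)=\frac{u^3}6+\frac{uh^2}2+O(|V|^4).
\]
Let $A_4=(\eta_4,q_4)$ and $A_5=(\eta_5,q_5)$ be the corresponding admissible pairs, with fluxes vanishing at $V=0$. By \eqref{compat}, $q_4=\eta_5+O(|V|^4)$ and $q_5=\eta_4+O(|V|^4)$. We take $D_3^\pm=\frac34(A_4\pm A_5)$.
\end{proof}

\begin{Lemma}\label{lem:unit}
There are $\eps_0\in(0,1]$ and $C_0>0$, depending only on $\gamma$ and $M$, such that, if $S+1\le T$ and $E(S)\le\eps_0^2$, then
\begin{equation}\label{unit}
\frac{\gamma+1}6E(S)^2\le\int_S^{S+1}\big(\av\Psi-\mathcal R\big)\,dt+C_0\,E(S)^{1/2}\,\mu\big((S,S+1)\times\T\big).
\end{equation}
\end{Lemma}
\begin{proof}
Suppose that the statement fails for $\eps_0=1/n$ and $C_0=n$, for every $n$. After translations in time, we obtain solutions $V_n$ in $\Omega=(0,1)\times\T$, with $\eps_n=E_n(0)^{1/2}\in(0,1/n]$, such that
\begin{equation}\label{contra}
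\int_\Omega\Psi(V_n)-\int_0^1\mathcal R_n\,dt+n\,\eps_n\,\mu_n(\Omega)<\frac{\gamma+1}6\,\eps_n^4 .
\end{equation}
Since $|\mathcal R_n|\le C\eps_n^4$, it follows from \eqref{coer} that
\begin{equation}\label{bounds}
\int_\Omega|V_n|^4\le C\eps_n^4,\qquad \mu_n(\Omega)\le\frac{C\eps_n^3}n .
\end{equation}
Below we pass to subsequences without changing notation.

\smallskip\noindent\emph{Step 1: truncation.}
Apply Lemma~\ref{lem:trunc} to $|V_n/\eps_n|^4$. We obtain $L_n\to\infty$, with $L_n\eps_n\to0$, such that the functions
\[
(w_n,z_n)=\eps_n^{-1}\big(w(V_n),z(V_n)\big)\,\mathbf 1_{\Omega_n},\qquad \Omega_n=\{|V_n|\le L_n\eps_n\},
\]
have equi-integrable fourth powers.

Let $k\le3$, and let $F=F_k(w,z)+O(|V|^{k+1})$, where $F_k$ is a homogeneous polynomial of degree $k$. The difference $\eps_n^{-k}F(V_n)-F_k(w_n,z_n)$ is bounded by $C\eps_n|V_n/\eps_n|^{k+1}$ on $\Omega_n$, and by $CL_n^{-1}|V_n/\eps_n|^{k+1}$ elsewhere. By \eqref{bounds},
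\begin{equation}\label{approx}
\eps_n^{-k}F(V_n)-F_k(w_n,z_n)\to0\quad\text{in }L^1(\Omega).
\end{equation}
For $\Psi$, which has order four, we use its sign. We have $\Psi\ge0$ outside $\Omega_n$, and $|V_n|\le L_n\eps_n\to0$ on $\Omega_n$. So \eqref{coer} gives
\begin{equation}\label{fatou}
\eps_n^{-4}\int_\Omega\Psi(V_n)\ge\int_\Omega Q(w_n,z_n)-o(1).
\end{equation}

\smallskip\noindent\emph{Step 2: decoupling of the two families.}
For $k=1,2,3$, the measures $\eps_n^{-k}\dv D_k^\pm(V_n)$ have total mass at most $C/n$, by Proposition~\ref{prop:diss} and \eqref{bounds}. Together with \eqref{approx}, this shows that
\[
(\partial_t+\partial_x)w_n^k\to0,\qquad(\partial_t-\partial_x)z_n^k\to0\qquad\text{in }W^{-1,1}(\Omega).
\]
Hence the weak limits of $w_n^k$ and $z_n^k$ in $L^{4/k}(\Omega)$ have the form $W_k(x-t)$ and $Z_k(x+t)$, with $W_k,Z_k\in L^{4/k}(\T)$.

Let $j,k\ge1$ with $j+k\le4$. The products $w_n^jz_n^k$ are equi-integrable. We apply Lemma~\ref{lem:dc} in $(0,1)^2$ to the fields $w_n^j\,(1,1)$ and $z_n^k\,(1,1)$, with exponents $4/j$ and $4/(4-j)$. It gives
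\[
\int_\Omega w_n^jz_n^k\to\int_0^1\!\!\int_\T W_j(x-t)Z_k(x+t)\,dx\,dt=\int_\T W_j\int_\T Z_k .
\]
Since $\av{\eta_0}=\av{\eta_1}=0$, \eqref{approx} shows that $\int_\T W_1=\int_\T Z_1=0$. Setting $a=\int_\T W_2$ and $b=\int_\T Z_2$, we conclude that
\begin{equation}\label{dec}
\int_\Omega w_nz_n\to0,\qquad\int_\Omega(w_n^3z_n+w_nz_n^3)\to0,\qquad\int_\Omega w_n^2z_n^2\to ab .
\end{equation}
Moreover $\int_\Omega w_n^4\ge(\int_\Omega w_n^2)^2\to a^2$, and likewise for $z_n$. Thus \eqref{Qwz} and \eqref{fatou} yield
\begin{equation}\label{limPsi}
\liminf_{n\to\infty}\eps_n^{-4}\int_\Omega\Psi(V_n)\ge\frac{\gamma+1}6(a^2+b^2)+(3\gamma-1)ab .
\end{equation}

\smallskip\noindent\emph{Step 3: the mean values.}
The quadratic part of $\eta_2$ and $q_3$ is $w^2+z^2$, and that of $\eta_3$ and $q_2$ is $w^2-z^2$. The quadratic part of $\rho u^2+(\gamma-1)\Pi$ is $\frac{\gamma+1}2(w^2+z^2)+(\gamma-3)wz$. By \eqref{approx} and \eqref{dec}, the integrals over $\Omega$ of these functions, divided by $\eps_n^2$, converge to $a+b$, $a-b$ and $\frac{\gamma+1}2(a+b)$ respectively.

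By Proposition~\ref{prop:diss}, the functions $\av{\eta_2}$ and $\av{\eta_3}$ vary on $(0,1)$ by at most $C\mu_n(\Omega)=o(\eps_n^2)$. Therefore
\[
\eps_n^{-2}\av{\eta_2}\to a+b,\qquad \eps_n^{-2}\av{\eta_3}\to a-b\qquad\text{in }L^\infty(0,1).
\]
Since $E_n(0)=\eps_n^2$, we have $a+b=1$. Finally,
\[
|\av{B_1}\wedge\av{B_2}|\le C\av{|V_n|^3}^2\le C\eps_n^2\av{|V_n|^4},
\]
and the time integral of this quantity is $O(\eps_n^6)$. Passing to the limit in \eqref{R}, we find
\begin{equation}\label{limR}
\eps_n^{-4}\int_0^1\mathcal R_n\,dt\to-\frac{\gamma+1}2(a+b)^2+\gamma\big((a+b)^2-(a-b)^2\big).
\end{equation}

\smallskip\noindent\emph{Step 4: conclusion.}
We subtract \eqref{limR} from \eqref{limPsi}. The coefficient of $ab$ is $(3\gamma-1)+(\gamma+1)-4\gamma=0$, so that
\[
\liminf_{n\to\infty}\eps_n^{-4}\left(\int_\Omega\Psi(V_n)-\int_0^1\mathcal R_n\,dt\right)\ge\frac{2(\gamma+1)}3(a^2+b^2)\ge\frac{\gamma+1}3 .
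\]
This contradicts \eqref{contra}.
\end{proof}

\subsection{End of the proofs of Proposition~\ref{prop:int} and Theorem~\ref{thm:main}}\label{se:end}

Assume first that $E(S)\le\eps_0^2$. Let $k\ge1$ be an integer with $S+k\le T$. We sum \eqref{unit} over the intervals $(S+j,S+j+1)$, $0\le j<k$. Using \eqref{master}, Proposition~\ref{prop:diss} and the monotonicity of $E$, we get
\[
\frac{\gamma+1}6\int_S^{S+k}E^2\,dt\le\int_S^{S+k}\big(\av\Psi-\mathcal R\big)\,dt+C_0E(S)^{3/2}\le CE(S)^{3/2}.
\]
If $T$ is finite, a last interval of length less than one contributes at most $E(S)^2\le E(S)^{3/2}$. This proves \eqref{int} when $E(S)\le\eps_0^2$.

Assume now that $E(S)>\eps_0^2$, and let $T_0$ be given by Proposition~\ref{prop:strong} for $\eps=\eps_0$. The times $t\le T_0$ contribute at most $CT_0$ to $\int_S^TE^2$. By the previous case, the times $t>T_0$ contribute at most $C\eps_0^3$. Since $E(S)^{3/2}>\eps_0^3$, we obtain \eqref{int} again, with a larger constant. Proposition~\ref{prop:int} is proved.

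To prove the theorem, set $y(t)=\int_t^TE^2\,ds$. By \eqref{int}, $y'=-E^2\le-cy^{4/3}$ almost everywhere. Hence $(y^{-1/3})'\ge c/3$ as long as $y>0$, and $y(t)\le Ct^{-3}$. Since $E$ is nonincreasing,
\[
\frac t2E(t)^2\le y(t/2)\le Ct^{-3},\qquad\text{that is,}\qquad E(t)\le Ct^{-2}.
\]
In view of \eqref{equiv}, this is the first estimate in \eqref{main}. The second one follows from \eqref{L4} and the bounds on $y$ and $E$. Remark~\ref{rem:norm} extends both estimates to an arbitrary mean state.\hfill$\blacksquare$

\begin{Remark}
The constant in \eqref{main} is not explicit, because Proposition~\ref{prop:strong} and Lemma~\ref{lem:unit} are proved by contradiction. We also do not obtain decay in $L^\infty$ or in total variation, which the theory of Glimm and Lax provides for small oscillations.
\end{Remark}

\section{Case of a simple wave}\label{se:opt}

A simple wave of amplitude $\eps$ dissipates nothing during a time of order $1/\eps$. This classical fact shows that the exponents in Theorem~\ref{thm:main} are optimal among estimates that hold uniformly under $\mathbf{(H)}$.

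\begin{Proposition}
Let $\gamma>1$ and $M>1$. There is $c>0$ such that, for every large enough $T$, there is a smooth solution satisfying $\mathbf{(H)}$ with $\bar\rho=1$ and
\[
\|\rho(t)-1\|_{L^2(\T)}=\frac cT\qquad\text{for all }t\in(0,T).
\]
Consequently, the right-hand sides in \eqref{main} cannot be replaced by functions $o(t^{-1})$ and $o(t^{-3})$ independent of the solution.
\end{Proposition}
\begin{proof}
If $u=(\rho^\theta-1)/\theta$, then for smooth positive $\rho$ the system \eqref{prob} reduces to
\[
\rho_t+\sigma(\rho)\rho_x=0,\qquad\sigma(\rho)=\frac{\rho^\theta-1}\theta+\rho^\theta .
\]
Take $\rho(0,x)=1+\eps\sin2\pi x$ with $\eps\le\frac12$. The method of characteristics gives a smooth solution for $t<c_1/\eps$, where $c_1>0$ depends only on $\gamma$. It satisfies $|\rho-1|\le\eps$, so it takes values in $\K$ when $\eps$ is small. Being smooth, it is an entropy solution, and it conserves $\int_\T(\rho-1)^2dx=\eps^2/2$. We choose $\eps=c_1/T$. The last assertion follows by testing \eqref{main} at times $t\in(T/4,T/2)$.
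\end{proof}

\begin{thebibliography}{99}
\bibitem{AMT} F. Ancona, E. Marconi and L. Talamini, Liouville type theorem and kinetic formulation for $2\times2$ systems of conservation laws, preprint.
\bibitem{BCM} S. Bianchini, R. M. Colombo and F. Monti, $2\times2$ systems of conservation laws with $L^\infty$ data, \emph{J. Differential Equations} 249 (2010), 3466--3488.
\bibitem{Bony} J.-M. Bony, Solutions globales born\'ees pour les mod\`eles discrets de l'\'equation de Boltzmann, en dimension 1 d'espace, \emph{Journ\'ees \'Equations aux d\'eriv\'ees partielles} (1987), Exp.~XVI.
\bibitem{CF} G.-Q. Chen and H. Frid, Decay of entropy solutions of nonlinear conservation laws, \emph{Arch. Ration. Mech. Anal.} 146 (1999), 95--127.
\bibitem{CDM} S. Conti, G. Dolzmann and S. M\"uller, The div--curl lemma for sequences whose divergence and curl are compact in $W^{-1,1}$, \emph{C. R. Math. Acad. Sci. Paris} 349 (2011), 175--178.
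\bibitem{Daf} C. M. Dafermos, Large time behavior of periodic solutions of hyperbolic systems of conservation laws, \emph{J. Differential Equations} 121 (1995), 183--202.
\bibitem{DCL} X. Ding, G.-Q. Chen and P. Luo, Convergence of the Lax--Friedrichs scheme for isentropic gas dynamics I, II, \emph{Acta Math. Sci.} 5 (1985); G.-Q. Chen, part III, \emph{ibid.} 6 (1986).
\bibitem{DiP83} R. J. DiPerna, Convergence of the viscosity method for isentropic gas dynamics, \emph{Comm. Math. Phys.} 91 (1983), 1--30.
\bibitem{DiP85} R. J. DiPerna, Compensated compactness and general systems of conservation laws, \emph{Trans. Amer. Math. Soc.} 292 (1985), 383--420.
\bibitem{GL} J. Glimm and P. D. Lax, \emph{Decay of solutions of systems of nonlinear hyperbolic conservation laws}, Mem. Amer. Math. Soc. 101, 1970.
\bibitem{Gol} F. Golse, Nonlinear regularizing effect for hyperbolic partial differential equations, in \emph{XVIth International Congress on Mathematical Physics}, World Scientific, 2010.
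\bibitem{GP} F. Golse and B. Perthame, Optimal regularizing effect for scalar conservation laws, \emph{Rev. Mat. Iberoam.} 29 (2013), 1477--1504.
\bibitem{Har} A. Haraux, $L^p$ estimates of solutions to some non-linear wave equations in one space dimension, \emph{Int. J. Math. Model. Numer. Optim.} 1 (2009), 146--154.
\bibitem{KMJC} M. Kafnemer, B. Mebkhout, F. Jean and Y. Chitour, $L^p$-asymptotic stability of 1D damped wave equations with localized and linear damping, arXiv:2104.05679 (2021).
\bibitem{Kom} V. Komornik, \emph{Exact controllability and stabilization. The multiplier method}, Masson--Wiley, 1994.
\bibitem{Lax} P. D. Lax, Hyperbolic systems of conservation laws II, \emph{Comm. Pure Appl. Math.} 10 (1957), 537--566.
\bibitem{LPS} P.-L. Lions, B. Perthame and P. E. Souganidis, Existence and stability of entropy solutions for the hyperbolic systems of isentropic gas dynamics in Eulerian and Lagrangian coordinates, \emph{Comm. Pure Appl. Math.} 49 (1996), 599--638.
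\bibitem{LPT} P.-L. Lions, B. Perthame and E. Tadmor, Kinetic formulation of the isentropic gas dynamics and $p$-systems, \emph{Comm. Math. Phys.} 163 (1994), 415--431.
\bibitem{PZ} R. Pan and K. Zhao, Initial boundary value problem for compressible Euler equations with damping, \emph{Indiana Univ. Math. J.} 57 (2008), 2257--2282.
\bibitem{Tar} L. Tartar, \emph{From hyperbolic systems to kinetic theory. A personalized quest}, Springer, 2008.
\end{thebibliography}

\appendix
\section{Appendix}

The first lemma contains the two inequalities used in Section~\ref{se:first}.

\begin{Lemma}\label{lem:ineq}
For $0\le\rho\le1$,
\[
\frac\rho2\Big(\frac{1-\rho^\theta}\theta\Big)^2\le\Pi,\qquad \Pi J\le PI .
\]
\end{Lemma}
\begin{proof}
By continuity we may assume that $0<\rho<1$. Set $\ell(\rho)=\int_\rho^1r^{\theta-1}dr=(1-\rho^\theta)/\theta$. Then
\[
-P=\int_\rho^1r^{2\theta}dr\ge\rho^{\theta+1}\ell .
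\]
By \eqref{ids}, $(\Pi/\rho)'=P/\rho^2$. Hence $(\Pi/\rho-\ell^2/2)'=P/\rho^2+\rho^{\theta-1}\ell\le0$. Since $\Pi/\rho-\ell^2/2$ vanishes at $\rho=1$, the first inequality follows.

On $(\rho,1)$, the function $|H|$ decreases and $r^{\gamma-1}$ increases. We have
\[
\Pi=\int_\rho^1|H|\,dr,\quad J=\int_\rho^1r^{\gamma-1}|H|\,dr,\quad -P=\int_\rho^1r^{\gamma-1}dr,\quad -I=\int_\rho^1H^2\,dr .
\]
Chebyshev's integral inequality gives $(1-\rho)J\le|P|\,\Pi$, and the Cauchy--Schwarz inequality gives $\Pi^2\le(1-\rho)|I|$. Thus $\Pi J\le|P|\,|I|=PI$.
\end{proof}

The next lemma is a classical form of the biting lemma.

\begin{Lemma}\label{lem:trunc}
Let $f_n\ge0$ be bounded in $L^1(\Omega)$, where $\Omega$ has finite measure. Along a subsequence, there are $K_n\to\infty$ such that $f_n\mathbf 1_{\{f_n\le K_n\}}$ is equi-integrable. The same then holds for any smaller sequence of levels.
\end{Lemma}
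\begin{proof}
Extract a subsequence such that $m_k=\lim_n\int f_n\mathbf 1_{\{f_n\le k\}}$ exists for every integer $k$. The numbers $m_k$ increase to a finite limit $m$. If the integers $K_n$ tend to infinity slowly enough, then $\int f_n\mathbf 1_{\{f_n\le K_n\}}\to m$. Hence $\lim_n\int f_n\mathbf 1_{\{k<f_n\le K_n\}}=m-m_k$, which tends to zero as $k\to\infty$.
\end{proof}

Finally, we state the div--curl lemma of Conti, Dolzmann and M\"uller. Here $W^{-1,1}$ denotes the dual of $W_0^{1,\infty}$.

\begin{Lemma}[\cite{CDM}]\label{lem:dc}
Let $\mathcal O\subset\R^2$ be a bounded Lipschitz domain, and let $1<p,p'<\infty$ be conjugate exponents. Assume that $X_n\rightharpoonup X$ in $L^p(\mathcal O;\R^2)$, that $Y_n\rightharpoonup Y$ in $L^{p'}(\mathcal O;\R^2)$, and that
\[
\dv X_n\to\dv X,\qquad\operatorname{curl}Y_n\to\operatorname{curl}Y\qquad\text{in }W^{-1,1}(\mathcal O).
\]
If $X_n\cdot Y_n$ is equi-integrable, then $X_n\cdot Y_n\to X\cdot Y$ in the sense of distributions, and hence weakly in $L^1(\mathcal O)$.
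\end{Lemma}

\end{document}
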